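\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hin}{h_{\mathrm{in}}}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\Sh}{\mathsf S_\hbar}
\newcommand{\sD}{\mathsf D}
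\newcommand{\sE}{\mathsf E}

\title[Quantum suppression of plasma echoes]{Quantum suppression of plasma echoes at positive density: Landau damping in Sobolev spaces and the sharp semiclassical threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Nonlinear Landau damping is proved for the three-dimensional Hartree equation with Coulomb interaction, for periodic perturbations of Penrose-stable homogeneous states. The corresponding theory for the Vlasov equation requires Gevrey-3 regularity. At fixed $\hbar$, damping is shown to hold in weighted $H^\sigma$ spaces for every $\sigma>1/2$ and to fail for $\sigma\le1/2$, and to persist for open sets of large data. Uniformly in $\hbar$, Gevrey-3 regularity is needed only up to frequency $1/\hbar$. In high Sobolev spaces the resulting stability threshold is $\hbar(\ln\hbar^{-1})^3$, and nonlinear echo cascades show that it is sharp up to a constant. For Gevrey-3 data, the Hartree solutions and their scattering profiles converge to those of the Vlasov--Poisson equation at rate $O(\hbar^2)$, uniformly in time.
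\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Hartree and Vlasov equations}
In mean-field theory, a quantum gas is described by a self-adjoint operator $\gamma(t)$ on $L^2(\R^3)$ and a classical gas by a function $f(t,x,\xi)$. They obey the \textit{Hartree equation} and the \textit{Vlasov equation},
\begin{align}
i\hbar\p_t\gamma&=\Big[-\frac{\hbar^2}{2}\Delta+V,\gamma\Big],\label{H}\\
\p_tf+\xi\cdot\nabla_xf&-\nabla V\cdot\nabla_\xi f=0,\label{V}
\end{align}
where $V=K*\rho$, and the density is $\rho(x)=\gamma(x,x)$ or $\rho=\int f\,d\xi$, respectively. A velocity profile $\mu$ gives steady states $\gamma_\mu=(2\pi\hbar)^3\mu(-i\hbar\nabla)$ and $f=\mu(\xi)$ of constant density.

For integrable $K$ and localised perturbations of a stable profile, Smith~\cite{Smith24,Smith26} showed that the two equations have the same large-time behaviour: both scatter in Sobolev spaces, and the limits $t\to\infty$ and $\hbar\to0$ commute. In that setting dispersion weakens the nonlinear resonances known as \textit{plasma echoes}.

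This paper treats the setting of Mouhot and Villani~\cite{MV}, in which the interaction may be Coulomb and the perturbation is periodic in space. There is then no dispersion, and echoes govern the nonlinear dynamics. The operators considered act on $L^2(\R^3)$ and commute with translations by $2\pi\Z^3$, so that the perturbation has finite size per unit volume and the momentum remains a continuous variable. It turns out that the quantum and classical theories are very different here. The results below measure the difference and locate the transition between them.

\subsection{Phase-space formulation}
The Wigner transform
\[
W^\hbar[\gamma](x,\xi)=(2\pi\hbar)^{-3}\int_{\R^3}e^{-i\xi\cdot y/\hbar}\gamma(x+\tfrac y2,x-\tfrac y2)\,dy
\]
of a periodic self-adjoint operator is a real function on $\T^3\times\R^3$, where $\T=\R/2\pi\Z$, and $W^\hbar[\gamma_\mu]=\mu$. Write $f=W^\hbar[\gamma]$ for $\hbar>0$, and let $\hbar=0$ stand for~\eqref{V}. The initial datum is $f(0)=\mu+\hin$, and the solution in the free-transport frame is
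\[
G(t,z,\xi)=\mu(\xi)+g(t,z,\xi):=f(t,z+t\xi,\xi).
\]
All data are real-valued. The Fourier transform is
\[
\widehat f(k,\eta)=(2\pi)^{-3}\int_{\T^3\times\R^3}e^{-ik\cdot x-i\eta\cdot\xi}f\,dxd\xi,\qquad(k,\eta)\in\Z^3\times\R^3,
\]
with $\widehat\mu(\eta):=\widehat\mu(0,\eta)$. The Fourier coefficients of the density are $\rho_k(t)=\widehat G(t,k,kt)$. As usual, $\jb{X}=(1+|X|^2)^{1/2}$.

\begin{definition}[Sobolev and truncated Gevrey norms]
Let $m_\hbar(r):=\min\{r,1/\hbar\}$. For $\sigma,a,\hbar\ge0$, set
\[
\norm{f}_{\G^{\sigma,a}_\hbar}^2:=\sum_{|\alpha|\le2}\sum_{k}\int_{\R^3}\jb{k,\eta}^{2\sigma}e^{2a\,m_\hbar(\jb{k,\eta})^{1/3}}|D_\eta^\alpha\widehat f(k,\eta)|^2\,d\eta,\qquad H^\sigma_2:=\G^{\sigma,0}_\hbar.
\]
\end{definition}
Thus $\G^{\sigma,a}_0$ is a Gevrey-3 space, while for each $\hbar>0$ the norm of $\G^{\sigma,a}_\hbar$ is equivalent to that of the weighted Sobolev space $H^\sigma_2$.

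\begin{definition}[The space $\X$]
Let $\mathcal Y$ be the completion of $C_c(\R^3)$ in the norm
\[
[\phi]:=\norm{\phi}_{L^\infty}+\norm{\phi}_{L^2}+\sup_{\eta\in\R^3,\,|e|=1}\int_\R|\phi(\eta+re)|\,dr,
\]
and let $\X$ be the space of $f$ with $\widehat f\in\ell^2(\Z^3;\mathcal Y)$.
\end{definition}
This space is contained in $L^2$ and contains $H^\sigma_2$ for every $\sigma>1/2$; see Lemma~\ref{lwp}.

\begin{definition}[Damped solutions]
A solution is \textit{damped} if it exists for all $t\ge0$, $\int_0^\infty\norm{\nabla V(t)}_{L^\infty}dt<\infty$, and $G(t)$ converges in $\X$ to a scattering state $G_\infty$ as $t\to\infty$.
\end{definition}
The density of a damped solution converges to a constant in $L^2(\T^3)$, by dominated convergence in $k$.

\subsection{Interaction kernel and stability}
The potential is $V=\sum_{k\ne0}\widehat K(k)\rho_ke^{ik\cdot x}$, the zero mode being removed by a neutralising background. Throughout, $\widehat K$ is real and even, and
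\[
|\widehat K(k)|\le C_K|k|^{-2}.
\]
The Coulomb and Newton interactions correspond to $\widehat K(k)=\pm|k|^{-2}$. Put
\[
\Sh(z):=\frac2\hbar\sin\frac{\hbar z}{2},\qquad\mathsf S_0(z):=z,\qquad\mathcal K_k(t):=\widehat K(k)\,\Sh(|k|^2t)\,\widehat\mu(kt).
\]

\begin{definition}[Penrose conditions]
For a given $\hbar$, the profile $\mu$ is \textit{Penrose-stable} if, for some $\kappa>0$,
\begin{equation}\label{penrose}
|\mathcal D(\lambda,k)|\ge\kappa\quad\text{for }\operatorname{Re}\lambda\ge0,\ k\in\Z^3\setminus\{0\},\qquad\text{where}\quad\mathcal D(\lambda,k):=1+\int_0^\infty e^{-\lambda t}\mathcal K_k(t)\,dt.
\end{equation}
It is \textit{uniformly stable} if there are $\kappa,\theta_0>0$ and $\delta\in(0,1]$ such that~\eqref{penrose} holds for all $\hbar\in(0,\delta]$ and $|D^\alpha\widehat\mu(\eta)|\lesssim e^{-\theta_0|\eta|}$ for $|\alpha|\le2$.
\end{definition}
For the repulsive Coulomb interaction, Maxwellians and Fermi--Dirac distributions of positive temperature are uniformly stable. This follows from the criterion in~\cite{Smith24} for positive radial profiles and integrable kernels with non-negative Fourier transform, applied to such a kernel whose transform is $|k|^{-2}$ for $|k|\ge1$.

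\subsection{Main results}
The first two theorems identify the critical Sobolev exponent for nonlinear Landau damping at fixed $\hbar$.

\begin{theorem}[Landau damping at fixed $\hbar$]\label{thmA}
Fix $\hbar>0$.
\begin{enumerate}[label=(\roman*)]
\item (Small data) Let $\mu\in\X$ be Penrose-stable. There exist $\ep_0,C>0$ such that, if $\norm{\hin}_\X\le\ep_0$, then the solution of~\eqref{H} is damped and
\[
\sup_{t\ge0}\norm{g(t)}_\X+\int_0^\infty\norm{\nabla V(t)}_{L^\infty}\,dt\le C\norm{\hin}_\X.
\]
In particular, this applies to small data in $H^\sigma_2$ for any $\sigma>1/2$.
\item (Large data) Let $\mathscr S$ be the set of real $f(0)\in\X$ whose solution is damped and has a scattering state with Penrose-stable spatial average. Then $\mathscr S$ is open in $\X$. For every real $F\in\X$ with Penrose-stable spatial average, $F(x-T\xi,\xi)$ belongs to $\mathscr S$ for all sufficiently large $T$.
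\end{enumerate}
\end{theorem}
Theorem~\ref{thmA} is proved in Section~\ref{secA}. It also covers the zero-temperature Fermi sea whenever~\eqref{penrose} holds, for instance at weak coupling, because the indicator function of a ball has Fourier transform $O(\jb\eta^{-2})$ and so lies in $\X$.

\begin{theorem}[Failure of damping for $\sigma\le1/2$]\label{thmB}
Fix $\hbar>0$ and assume $\widehat K(e_1)\ne0$. Let $\mu(\xi)=F(|\xi|^2/2)$ be Penrose-stable, where $F$ is holomorphic and $O(e^{-c\operatorname{Re}z})$, $c>0$, within a fixed distance of $[0,\infty)$, and is positive at real points. For every $\ep>0$ there is a non-negative steady solution $\gamma$ of~\eqref{H} with $\nabla V\not\equiv0$ and $\norm{W^\hbar[\gamma]-\mu}_{H^{1/2}_2}\le\ep$.
\end{theorem}
This includes Maxwellians and Fermi--Dirac distributions, and is proved in Section~\ref{secB}. The next two theorems describe how the Gevrey-3 theory of the Vlasov equation is recovered as $\hbar\to0$.

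\begin{theorem}[Uniform damping and semiclassical convergence]\label{thmC}
Let $\mu$ be uniformly stable and $\sigma\ge13$. There exist $c_0,C>0$, depending only on $\sigma$, $K$ and $\mu$, such that the following holds for all $a\in(0,1]$ and $\hbar\in(0,\delta]$.
\begin{enumerate}[label=(\roman*)]
\item If $\ep:=\norm{\hin}_{\G_\hbar^{\sigma+1,3a}}\le c_0a^3$, then the solution of~\eqref{H} is global, and there is a profile $h_\infty$ such that, for $t\ge0$ and $k\neq0$,
\begin{equation}\label{decay}
|\rho_k(t)|\le C\ep\jb{k,kt}^{-\sigma}e^{-a\,m_\hbar(\jb{k,kt})^{1/3}},\qquad\norm{g(t)-h_\infty}_{H^{\sigma-4}_2}\le C\ep\jb t^{-2}.
\end{equation}
\item If $\ep:=\norm{\hin}_{\G_0^{\sigma+8,3a}}\le c_0a^3$, then the Vlasov solution $g^0$ with datum $\hin$ is global and satisfies~\eqref{decay} with $\hbar=0$. The Hartree solution $g^\hbar$ with the same datum satisfies
\begin{equation}\label{rate}
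\sup_{t\in[0,\infty]}\norm{g^\hbar(t)-g^0(t)}_{H^{\sigma-3}_2}+\sup_{t\ge0,\,k\ne0}\jb{k,kt}^\sigma|\rho^\hbar_k(t)-\rho^0_k(t)|\le C\ep\hbar^2,
\end{equation}
where $t=\infty$ refers to the scattering profiles.
\end{enumerate}
\end{theorem}

\begin{theorem}[Quantum echo cascades]\label{thmD}
Let $\widehat K(k)=\pm|k|^{-2}$ and let $\mu$ be uniformly stable. There exist $c,\hbar_0>0$ and a real function $b$, with $\widehat b$ smooth and compactly supported, such that the following holds. For every $\hbar\in(0,\hbar_0]$ and every integer $1\le n\le\hbar^{-1/3}$, there is a real $\uin$ with
\[
\operatorname{supp}\widehat{\uin}\subset\{\jb{k,\eta}\le4/\hbar\},\qquad\norm{\uin}_{H^0_2}\le\hbar^6e^{-3n},
\]
for which the solution of~\eqref{H} with $\hin=\hbar n^3b+\uin$ exists on $[0,4/\hbar]$ and satisfies
\[
\sup_{\pi/\hbar\le t\le4/\hbar}|\rho_{e_1}(t)|\ge c\hbar^9.
\]
\end{theorem}
Theorems~\ref{thmC} and~\ref{thmD} are proved in Sections~\ref{secC} and~\ref{secD}. Together they determine the size of the Sobolev ball on which Landau damping is uniform.

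\begin{corollary}[Sharp Sobolev threshold]\label{cor}
Let $\widehat K(k)=\pm|k|^{-2}$, let $\mu$ be uniformly stable and let $\sigma\ge15$. There exist $c,C>0$ such that, for all sufficiently small $\hbar$:
\begin{enumerate}[label=(\roman*)]
\item if $\norm{\hin}_{H^\sigma_2}\le c\,\hbar(\ln\hbar^{-1})^3$, then the solution is global, scatters in $H^{\sigma-6}_2$, and satisfies
\[
|\rho_k(t)|\le C\norm{\hin}_{H^\sigma_2}\jb{k,kt}^{2-\sigma}\qquad(t\ge0,\ k\ne0);
\]
\item there is a datum with $\norm{\hin}_{H^\sigma_2}\le C\hbar(\ln\hbar^{-1})^3$ whose solution satisfies $|\rho_{e_1}(t)|\ge c\,t^{-9}$ at some time $t\in[\pi/\hbar,4/\hbar]$.
\end{enumerate}
\end{corollary}
The exponent $9$ does not depend on $\sigma$. Above the threshold, therefore, additional Sobolev regularity no longer gives additional decay uniformly in $\hbar$.

\begin{remark}[Sharpness and scope]\leavevmode
\begin{itemize}
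\item The condition $\ep\le c_0a^3$ is optimal up to the constant. Fix $a\in(0,1/3]$ and take $n=\lfloor3a\hbar^{-1/3}\rfloor$ in Theorem~\ref{thmD}. For small $\hbar$, the datum has norm $O(a^3)$ in $\G^{\sigma+1,3a}_\hbar$, yet~\eqref{decay} fails. The same data have norm $O(a^3)$ in any Gevrey space with weight $e^{\lambda\jb{k,\eta}^s}$, $s<1/3$, so no such space gives damping uniformly in $\hbar$.
\item Theorem~\ref{thmD} concerns a finite time interval and does not decide whether its solutions are eventually damped. Its data are self-adjoint, but positivity of $\gamma$ is not imposed.
\item Periodicity keeps the wave vectors away from zero. Localised perturbations with Coulomb interaction, which excite long-wave plasmons, are not considered.
\end{itemize}
\end{remark}

\subsection{Existing results}
\subsubsection{Echoes in the Vlasov equation}
Nonlinear Landau damping on the torus was established by Mouhot and Villani~\cite{MV}. It was extended to Gevrey exponents $s>1/3$ in~\cite{BMM16}, with a shorter proof in~\cite{GNR}, and to $s=1/3$ in~\cite{IPWW}. The statement about the Vlasov equation in Theorem~\ref{thmC}(ii) is thus known, and is recovered here through the limit. Bedrossian~\cite{Bed21} showed that echo cascades prevent a general extension to Sobolev spaces; see also~\cite{Zil,Luo}. Lin and Zeng~\cite{LZ} constructed undamped waves near homogeneous states in $H^\sigma$ for $\sigma<3/2$. Large damped solutions with analytic scattering states go back to~\cite{CM}.

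Collisions are known to restore damping in Sobolev spaces, below a threshold that depends on the collision frequency~\cite{Bed17,CLN,ZZ}. Corollary~\ref{cor} is a counterpart of these results for a reversible Hamiltonian equation, with $\hbar$ in place of the collision frequency.

\subsubsection{The Hartree equation at positive density}
Scattering near homogeneous states has been proved for localised perturbations and short-range interactions~\cite{LS14,CHP,BHS,You,Smith24}, and with a small exchange term~\cite{NY26}. The works~\cite{NY23,BGLN} treat the Coulomb interaction at the linearised level. The semiclassical limit was obtained in weak form in~\cite{LS20}. Smith~\cite{Smith26} proved strong convergence for integrable kernels and localised data, at rate $\hbar^2$ on finite intervals and $(\ln\hbar^{-1})^{-1/3}$ uniformly in time. That the commutator saves a derivative at fixed $\hbar$ is used in~\cite{You} and discussed in~\cite{Smith24}. Quantum echoes were studied formally and numerically in~\cite{MF}. None of these works gives nonlinear damping for periodic perturbations or a threshold in $\hbar$.

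\subsection{Outline of proof}
Consider a wave of velocity frequency $\eta$ on an inhomogeneous background of size $\ep$. It creates density in mode $k$ near time $\eta/k$, and this excites mode $k-1$, with an amplification of order
\[
\frac{\ep}{k^3}\,|\Sh(\eta)|\lesssim\frac{\ep}{k^3}\min\Big\{|\eta|,\frac1\hbar\Big\}.
\]
The product over $k$ is at most $\exp(C(\ep\min\{|\eta|,1/\hbar\})^{1/3})$. For $\hbar>0$ this is bounded in $\eta$, whatever the size of $\ep$. At $\eta=\pi/\hbar$ it becomes a power of $\eta$ when $\ep$ is of order $\hbar(\ln\hbar^{-1})^3$.

Section~\ref{secframe} sets up the equations. Section~\ref{secA} shows that the late-time echo operator is compact and triangular up to a small error. Section~\ref{secB} adapts the bifurcation argument of~\cite{LZ}, with the resonance at zero velocity replaced by Bragg reflection. Section~\ref{secest} combines the hierarchy of norms of~\cite{BMM16} with a truncated version of the weight of~\cite{IPWW}, and Section~\ref{secC} deduces Theorem~\ref{thmC}. Section~\ref{secD} perturbs a freely streaming wave, as in~\cite{Bed21,Zil}. Because the sine attains its maximum, the linearised upper and lower bounds agree up to polynomial factors, which makes the nonlinear argument short.

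\section{Moving-frame formulation}\label{secframe}
The Wigner transform of $[e^{i\ell\cdot x},\gamma]$ is $e^{i\ell\cdot x}\big(f(x,\xi-\frac\hbar2\ell)-f(x,\xi+\frac\hbar2\ell)\big)$, and the kinetic term becomes free transport. Hence, as in~\cite[Section~2]{Smith26}, equations~\eqref{H} and~\eqref{V} read
\begin{equation}\label{eq}
\p_tG=N[G,G],\qquad\text{or equivalently}\qquad\p_tg=N[g,\mu]+N[g,g],
\end{equation}
where $N=N^\hbar$ is given by
\begin{equation}\label{N}
\widehat{N[f,g]}(t,k,\eta)=-\sum_{\ell\ne0}\widehat K(\ell)\,\widehat f(\ell,\ell t)\,\Sh\big(\ell\cdot(\eta-kt)\big)\,\widehat g(k-\ell,\eta-\ell t).
\end{equation}
Solutions are understood in this form. If $f$ is real, then $N[f,\cdot\,]$ is skew-adjoint on $L^2$, since it represents $(i\hbar)^{-1}$ times the commutator with a self-adjoint operator.

The following notation is used for the frequencies in~\eqref{N}:
\[
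X=(k,\eta),\qquad Y=(\ell,\ell t),\qquad X'=X-Y.
\]
Here $\jb Y\simeq|Y|=|\ell|\jb t$ and $|\eta-kt|\le\jb t|X'|$. With $\Sh$ evaluated as in~\eqref{N}, it follows that
\begin{equation}\label{Sbounds}
|\Sh|\le\min\{|Y||X'|,2/\hbar\},\qquad|\nabla_\eta\Sh|\le|\ell|,\qquad|\nabla_\eta^2\Sh|\le\hbar|\ell|^2.
\end{equation}

\begin{lemma}[Local well-posedness]\label{lwp}
If $\sigma>1/2$, then $H^\sigma_2$ embeds in $\X$. For $\hbar>0$, equation~\eqref{eq} is locally well-posed in $\X$, and in $H^\sigma_2$ for $\sigma\ge2$. Solutions are $C^1$ in time, remain real, and continue while their norm is bounded. Moreover,
\begin{equation}\label{gronwall}
\int_T^t\norm{\p_sG}_\X\,ds\le\norm{G(T)}_\X\big(e^{2I/\hbar}-1\big),\qquad I:=\sum_{\ell\ne0}|\widehat K(\ell)|\norm{\rho_\ell}_{L^1(T,t)}.
\end{equation}
\end{lemma}
\begin{proof}
Cauchy--Schwarz along a line, followed by the Sobolev embedding in the two transverse variables, bounds the line integrals in $[\phi]$ by $C_\sigma\sum_{|\alpha|\le2}\norm{\jb\eta^\sigma D^\alpha\phi}_{L^2}$. The same quantity controls $\norm\phi_{L^\infty}$ and $\norm\phi_{L^2}$, which gives the embedding. Since $[\,\cdot\,]$ is translation-invariant and $\widehat K\in\ell^2(\Z^3)$,
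\[
\norm{N[f,g]}_\X\le\frac2\hbar\sum_{\ell\ne0}|\widehat K(\ell)\widehat f(\ell,\ell t)|\,\norm g_\X\lesssim\hbar^{-1}\norm f_\X\norm g_\X.
\]
For $H^\sigma_2$, note that $\widehat K(\ell)D_\eta^\beta\Sh$ is bounded for $|\beta|\le2$, and that $\norm{\jb Y^\sigma\widehat f(Y)}_{\ell^2}\lesssim\norm f_{H^\sigma_2}$. The inequality $\jb X^\sigma\lesssim\jb Y^\sigma+\jb{X'}^\sigma$ and Young's inequality then show that $N$ is bounded on $H^\sigma_2$. In both spaces $N$ is strongly continuous in $t$, so~\eqref{eq} is an ordinary differential equation. Estimate~\eqref{gronwall} is Gr\"onwall's inequality.
\end{proof}

If $\p_tu=N[u,\mu]+F$ for $t\ge T$, then integrating and setting $\eta=kt$ shows that $\rho_k(t)=\widehat u(t,k,kt)$, $k\ne0$, solves
\begin{equation}\label{volterra}
\rho_k(t)+\int_T^t\mathcal K_k(t-s)\rho_k(s)\,ds=S_k(t):=\widehat u(T,k,kt)+\int_T^t\widehat F(s,k,kt)\,ds.
\end{equation}
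Thus $\rho_k=S_k+\mathcal R_k*S_k$, where $\mathcal R_k$ is the resolvent kernel, whose Laplace transform is $1/\mathcal D-1$.

\begin{lemma}[Resolvent bounds]\label{resolvent}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Fix $\hbar>0$. Penrose stability is an open condition on $\mu\in\X$, and implies $\sup_k\norm{\mathcal R_k}_{L^1}<\infty$.
\item If $\mu$ is uniformly stable, then $|\mathcal R_k(t)|\le C|k|^{-1}e^{-\theta|k|t}$, with $C,\theta>0$ independent of $\hbar\in(0,\delta]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The bound $\norm{\mathcal K_k}_{L^1}\le2C_K\hbar^{-1}|k|^{-3}[\widehat\mu]$ gives openness, and a Neumann series then handles all large $k$. For the finitely many remaining $k$, use the Paley--Wiener theorem~\cite[Chapter~2, Theorem~4.1]{GLS}: the resolvent of an integrable kernel is integrable if $\mathcal D$ has no zero in $\operatorname{Re}\lambda\ge0$.

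(ii) The rescaled kernel $\mathsf k(\zeta)=|k|^{-1}\mathcal K_k(\zeta/|k|)$ is $O(|k|^{-2}\zeta e^{-\theta_0\zeta})$. Its Laplace transform $\widetilde{\mathsf k}$ therefore has a uniformly bounded derivative on $\operatorname{Re}z\ge-\theta_0/2$. Hence $|1+\widetilde{\mathsf k}|\ge\kappa/2$ on $\operatorname{Re}z\ge-\theta$, for some $\theta\in(0,\theta_0/2]$. The rescaled resolvent has transform $-\widetilde{\mathsf k}+\widetilde{\mathsf k}^2/(1+\widetilde{\mathsf k})$. By Plancherel's theorem, the last term has $L^1$ norm $O(|k|^{-4})$ on every vertical line in $\operatorname{Re}z\ge-\theta$. Inverting on $\operatorname{Re}z=-\theta$ gives the claim.
\end{proof}

\section{Landau damping at fixed \texorpdfstring{$\hbar$}{hbar}}\label{secA}
Both parts of Theorem~\ref{thmA} follow from one statement, in which the reference state may be large. Constants in this section depend on $\hbar$ and on that state.

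\begin{proposition}[Late-time stability]\label{late}
Let $F\in\X$ have Penrose-stable spatial average $\mu$, and put
\[
b:=F-\mu,\qquad\omega(T):=\Big\lVert\,|k|\int_T^\infty|\widehat b(k,kt)|\,dt\Big\rVert_{\ell^2_k},
\]
so that $\omega(T)\to0$ as $T\to\infty$. There exist $\ep_0,C>0$ and $T_0\ge0$, with $T_0=0$ if $b=0$, such that the following holds. If $T\ge T_0$ and $\norm{G(T)-F}_\X\le\ep_0$, then $G$ exists on $[T,\infty)$, converges in $\X$, and satisfies
\[
\sup_{t\ge T}\norm{G(t)-F}_\X+\int_T^\infty\norm{\nabla V}_{L^\infty}dt\le C\big(\norm{G(T)-F}_\X+\omega(T)\big).
\]
\end{proposition}
\begin{proof}
Let $[T,T']$ be an interval of existence. Set $u:=G-F$ and $y_k:=|k|\norm{\rho_k}_{L^1(T,T')}$ for $k\ne0$. The quantities $I$ in~\eqref{gronwall} and $\int_T^{T'}\norm{\nabla V}_{L^\infty}dt$ are both $O(\norm y_{\ell^2})$, because $|k|^{-2}\in\ell^2(\Z^3)$.

\emph{Step 1: the density inequality.} For fixed $s$, the point $kt-\ell s$ moves along a line with speed $|k|$. Thus, for any $v\in C([T,T'];\X)$, Fubini's theorem and Minkowski's inequality give
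\begin{equation}\label{lines}
\Big\lVert\,|k|\int_T^{T'}\Big|\int_T^t\widehat{N[G,v]}(s,k,kt)\,ds\Big|\,dt\Big\rVert_{\ell^2_k}\le\frac{2I}\hbar\sup_s\norm{v(s)}_\X.
\end{equation}
With $v=G$, this shows that $y\in\ell^2$, and $\norm y_{\ell^2}$ is continuous in $T'$ by dominated convergence. Now write $\p_tG=N[G,\mu]+N[G,b]+N[G,u]$. Equation~\eqref{volterra}, Lemma~\ref{resolvent}(i) and~\eqref{lines} with $v=u$ give, componentwise,
\begin{equation}\label{yineq}
y\le M(T)y+z,\qquad\norm z_{\ell^2}\lesssim\norm{u(T)}_\X+\omega(T)+\norm y_{\ell^2}\sup_s\norm{u(s)}_\X,
\end{equation}
where the echo matrix is
\[
M_{k\ell}(T):=C|\ell|^{-3}\sup_{s\ge T}|k|\int_s^\infty|\widehat b(k-\ell,kt-\ell s)|\,dt\le C|\ell|^{-3}[\widehat b(k-\ell)]=:\overline M_{k\ell}.
\]

\emph{Step 2: the echo matrix is almost triangular.} The matrix $\overline M$ is Hilbert--Schmidt and vanishes on the diagonal. Suppose $|k|\ge|\ell|$ and $k\ne\ell$. Then $k$ does not lie on the segment $[0,\ell]$, so $|kt-\ell s|\ge c_{k,\ell}T$ for $T\le s\le t$. Since $\widehat b(k-\ell)$ is a limit in $\mathcal Y$ of compactly supported functions, $M_{k\ell}(T)\to0$ as $T\to\infty$. By dominated convergence, $M(T)\le M^\triangle+M'(T)$ entrywise, where
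\[
M^\triangle_{k\ell}:=\overline M_{k\ell}\mathbf 1_{|k|<|\ell|},\qquad\norm{M'(T)}_{\mathrm{HS}}\to0.
\]
The adjoint of $M^\triangle$ has no non-zero eigenvalue, as one sees by evaluating the eigenvalue equation at a shortest vector in the support of an eigenvector. Being compact, $M^\triangle$ has spectral radius zero, and $\sum_j(M^\triangle)^j$ converges in norm. Its entries are non-negative, so iteration of~\eqref{yineq} yields
\begin{equation}\label{yfinal}
\norm y_{\ell^2}\lesssim\norm{u(T)}_\X+\omega(T)+\Big(\norm{M'(T)}_{\mathrm{HS}}+\sup_s\norm{u(s)}_\X\Big)\norm y_{\ell^2}.
\end{equation}

\emph{Step 3: continuation.} As long as $\norm y_{\ell^2}\le1$, estimate~\eqref{gronwall} gives $\sup_s\norm{u(s)}_\X\le\norm{u(T)}_\X+C\norm y_{\ell^2}$. Take $\ep_0$ small and $T_0$ large; if $b=0$, then $\omega$ and $M'$ vanish and $T_0=0$ is allowed. Continuity in $T'$ and~\eqref{yfinal} show that $\norm y_{\ell^2}\lesssim\norm{u(T)}_\X+\omega(T)$ throughout the lifespan. By~\eqref{gronwall}, the solution is global and $\p_tG$ is integrable with values in $\X$.
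\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Part (i) is the case $F=\mu$, $T=0$. For (ii), let $G^*$ be a solution with datum in $\mathscr S$, and let $F$ be its scattering state. Choose $T$ so large that $\norm{G^*(T)-F}_\X$ and $\omega(T)$ are small. By continuous dependence on $[0,T]$, Proposition~\ref{late} applies to every solution with a nearby datum. Its scattering state is close to $F$, and so has a Penrose-stable average by Lemma~\ref{resolvent}(i). For the last assertion, apply the proposition with $G(T)=F$ and translate time by $T$; free transport is an isometry of $\X$ that preserves spatial averages.
\end{proof}

\section{Steady states at the critical regularity}\label{secB}
\begin{proof}[Proof of Theorem~\ref{thmB}]
Write $\xi=(\xi_1,\xi')$. Constants depend on $\hbar$, $K$ and $F$.

\emph{Step 1: a marginal homogeneous state close to $\mu$.} Let $\nu(\xi)$ be a Schwartz function that is even in $\xi_1$, with marginal $\overline\nu(p)=\int\nu(p,\xi')\,d\xi'$. For an integer $q\ge1$, its dielectric function at $\lambda=0$, $k=qe_1$ is $D_q[\nu]=1+\widehat K(qe_1)\Pi_q[\nu]$, where
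\begin{equation}\label{Pi}
\Pi_q[\nu]=-\int_\R\frac{\overline\nu(p+\hbar q/2)-\overline\nu(p-\hbar q/2)}{\hbar qp}\,dp=-\mathrm{p.v.}\!\int_\R\frac{\overline\nu(p)}{p^2-\hbar^2q^2/4}\,dp.
\end{equation}
Set $\psi_j(E):=2^j(E-\hbar^2/8)\exp(-4^j(E-\hbar^2/8)^2)$ and $\mu_j:=\psi_j(\xi_1^2/2)\mu$. These functions concentrate at distance $O(2^{-j})$ from the Bragg planes $\xi_1=\pm\hbar/2$. By~\eqref{Pi},
\[
\Pi_1[\mu_j]=-2^{j-1}\int e^{-4^j(p^2/2-\hbar^2/8)^2}\,\overline\mu(p)\,dp\le-c<0,\qquad\sup_{q\ge2}|\Pi_q[\mu_j]|\lesssim2^{-j},
\]
the second bound holding because the poles for $q\ge2$ stay away from those planes. Also $\norm{\mu_j}_{H^i_2}\lesssim2^{j(i-1/2)}$ for $i=0,1$, whence $|\jb{\mu_j,\mu_{j'}}_{H^{1/2}_2}|\lesssim2^{-|j-j'|/2}$.

Define $\chi_J:=\sum_{j=1}^J\psi_j$, which is bounded on $\R$ uniformly in $J$, and
\[
F_\tau(E,\xi'):=(1+\tau\chi_J(E))F(E+|\xi'|^2/2),\qquad\nu_\tau(\xi):=F_\tau(\xi_1^2/2,\xi')=\mu+\tau\sum_{j=1}^J\mu_j.
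\]
The affine function $\tau\mapsto D_1[\nu_\tau]$ has slope at least $cJ$ in absolute value, so it vanishes at some $\tau_J=O(1/J)$. Then $\norm{\nu_{\tau_J}-\mu}_{H^{1/2}_2}\lesssim J^{-1/2}$. Fix $J$ so large that this norm is at most $\ep/2$, that $1+\tau_J\chi_J\ge1/2$ on $\R$, and that $|D_q[\nu_{\tau_J}]|\ge\kappa/2$ for all $q\ge2$.

\emph{Step 2: inhomogeneous states.} Let $\mathcal A$ be the space of real, even, mean-zero $V(x_1)$ with $\sum_q\jb q^5|\widehat V_q|<\infty$. For small $V\in\mathcal A$, let
\[
H_V:=-\tfrac{\hbar^2}2\p_{x_1}^2+V,\qquad\gamma_{\tau,V}:=(2\pi\hbar)^3F_\tau(H_V,-i\hbar\nabla_{x'}).
\]
This operator commutes with $-\frac{\hbar^2}2\Delta+V$, and it is non-negative for $\tau$ near $\tau_J$. Let $\mathcal C$ be the contour at a small fixed distance from $[0,\infty)$. Cauchy's formula and the resolvent expansion show that the $q$-th Fourier coefficient in $x_1$ of $W^\hbar[\gamma_{\tau,V}]-\nu_\tau$ is
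\begin{equation}\label{series}
\sum_{n\ge1}\ \sum_{q_1+\dots+q_n=q}\widehat V_{q_1}\cdots\widehat V_{q_n}\frac1{2\pi i}\int_{\mathcal C}F_\tau(z,\xi')\prod_{i=0}^n\frac1{z-p_i^2/2}\,dz,
\end{equation}
where $p_0=\xi_1-\hbar q/2$ and $p_i=p_{i-1}+\hbar q_i$. On $\mathcal C$, each factor in the product is bounded, and is also $O(\jb z\jb{p_i}^{-2})$. The product and its $\xi_1$-derivative are therefore at most
\[
C^n\jb z^3\jb{p_0}^{-2}\jb{p_n}^{-2}\lesssim C^n\jb z^3\jb q^4\jb{\xi_1}^{-4}.
\]
The function $F_\tau$ and its $\xi'$-gradient decay exponentially in $\operatorname{Re}z$ and $|\xi'|^2$. The second bound shows that $(\tau,V)\mapsto W^\hbar[\gamma_{\tau,V}]$ is analytic with values in $H^1_2$ for small $V$. The first, integrated in $\xi_1$, shows that
\[
\Phi(\tau,V):=V-K*\rho_{\gamma_{\tau,V}}
\]
is analytic with values in $\mathcal A$; reality and evenness follow from those of $V$. Zeros of $\Phi$ are steady solutions of~\eqref{H}, and $\Phi(\tau,0)=0$.

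\emph{Step 3: bifurcation.} The term $n=1$ of~\eqref{series} is $\widehat V_q$ times a divided difference of $F_\tau$. Comparison with~\eqref{Pi} shows that $D_V\Phi(\tau,0)$ multiplies $\cos qx_1$ by $D_q[\nu_\tau]$. At $\tau=\tau_J$, its kernel is spanned by $\cos x_1$, and its range is the closed subspace $\{\widehat V_1=0\}$ of codimension one. Since $\p_\tau D_1[\nu_\tau]\ne0$, the vector $\p_\tau D_V\Phi\,\cos x_1$ lies outside the range. These are the hypotheses of the Crandall--Rabinowitz theorem~\cite[Theorem~1.7]{CR}, which provides zeros $(\tau,V)\to(\tau_J,0)$ with $V\ne0$. Their Wigner transforms tend to $\nu_{\tau_J}$ in $H^1_2$, and so eventually lie within $\ep$ of $\mu$ in $H^{1/2}_2$.
\end{proof}

\section{Estimates uniform in \texorpdfstring{$\hbar$}{hbar}}\label{secest}
In this section $\mu$ is uniformly stable, $\sigma\ge13$, $a\in(0,1]$, $\hbar\in(0,\delta]$ and $m=m_\hbar$. Implicit constants do not depend on $a$, $\hbar$ or the time interval.

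\subsection{The weight}
For $r\ge1$, define $\Gamma(r):=a\,m(r)^{1/3}$ and
\[
\Lambda(t,r):=\Gamma(r)\Big(1+(1+t)^{-1/2}+\big(1+t\,\Gamma(r)/r\big)^{-1/2}\Big),\qquad A(t,X):=e^{\Lambda(t,\jb X)}.
\]
The second term absorbs the commutator with transport. The third decreases while the echo chain at frequency $r$ passes through the modes $|k|\lesssim\Gamma(r)$.

\begin{lemma}[Properties of the weight]\label{weight}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\Gamma\le\Lambda\le3\Gamma$ and $-\p_t\Lambda\ge\frac12(1+t)^{-3/2}\Gamma$.
\item $0\le\p_r\Lambda\le\Lambda/r$ almost everywhere, and $A(t,X_1+X_2)\le A(t,X_1)A(t,X_2)$.
\item Let $k,\ell\in\Z^3\setminus\{0\}$, $0\le s\le t$, $X=(k,kt)$ and $X'=(k-\ell,kt-\ell s)$. Then
\[
\frac{A(t,X)}{A(s,X)}\,\big|\Sh(\ell\cdot k(t-s))\big|\lesssim a^{-3}|\ell|^3\jb{X'}^5.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate. The function $\Gamma$ is non-decreasing and $v:=\Gamma/r$ is non-increasing, so $\Lambda$ is non-decreasing in $r$. As $v(1+tv)^{-1/2}$ increases with $v$, the quotient $\Lambda/r$ is non-increasing. Hence $\Lambda$ is subadditive in $r$, and (ii) follows.

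For (iii), use the identity $k(t-s)=(kt-\ell s)-(k-\ell)s$. If $k=\ell$ or $s\le2\jb{X'}$, it gives $|k|(t-s)\le3\jb{X'}^2$, and the claim follows from $|\Sh(z)|\le|z|$. Otherwise $s>2$ and $|k|(t-s)\ge s/2$, which implies
\begin{equation}\label{gap}
t-s\ge\frac t{4|k|}.
\end{equation}
Put $r:=\jb X$ and $\tau:=\Gamma(r)/|k|$. One has $\jb{\ell,\ell s}\le2r\jb{X'}$ and $|k|\le2|\ell|\jb{X'}$. Hence~\eqref{Sbounds} gives
\[
|\Sh|\lesssim\jb{X'}^2m(r)\lesssim|\ell|^3\jb{X'}^5\,\frac{m(r)}{|k|^3}=a^{-3}|\ell|^3\jb{X'}^5\tau^3.
\]
This suffices if $\tau\le1$. If $\tau>1$, note that $r\simeq|k|t$, so that $tv\simeq\tau$. By~\eqref{gap},
\[
\Lambda(s,r)-\Lambda(t,r)\ge\tfrac12\Gamma(r)(t-s)v(1+tv)^{-3/2}\gtrsim\tau^{1/2},
\]
and $\tau^3e^{-c\tau^{1/2}}$ is bounded.
\end{proof}

\subsection{The stability estimate}
For a weight $B(t,X)$, let $\norm u_B^2:=\sum_{|\alpha|\le2}\norm{BD_\eta^\alpha\widehat u}^2_{\ell^2L^2}$, and set $B_n:=A\jb X^n$. Functions of $r$ are evaluated at $r=\jb X$. The weights used below change by a bounded factor on unit balls, so the local Sobolev embedding in $\eta$ gives
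\begin{equation}\label{embed}
\big\lVert\sup_\eta B|\widehat u|\big\rVert_{\ell^2_k}\lesssim\norm u_B.
\end{equation}
On an interval $[0,T]$, define
\begin{align*}
\sD_\sigma[u]&:=\Big\lVert\sup_{t\le T}B_\sigma(t,k,kt)|\widehat u(t,k,kt)|\Big\rVert_{\ell^2(k\ne0)},\\
\sE_\sigma[u]&:=\sD_\sigma[u]+\sup_{t\le T}\Big(\norm{u(t)}_{B_{\sigma-3}}+\jb t^{-3}\norm{u(t)}_{mB_\sigma}\Big).
\end{align*}
For $\hbar>0$, the factors $A$ and $m$ are bounded. If $u\in C^1([0,T];H^\sigma_2)$, these quantities are therefore finite and continuous in $T$, by~\eqref{embed} applied to $u(0)$ and $\p_tu$. The next estimate applies both to a solution and to a difference of solutions.

\begin{proposition}[Stability estimate]\label{stability}
There is $c_1>0$ with the following property. Let $u\in C^1([0,T];H^\sigma_2)$ solve
\[
\p_tu=N[u,\mu]+N[g_1,u]+N[u,g_2]+E,
\]
where $g_1$ is real and $\ep_1:=\sE_\sigma[g_1]+\sE_{\sigma+5}[g_2]\le c_1a^3$. Then
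\[
\sE_\sigma[u]\lesssim d:=\norm{u(0)}_{B_{\sigma+1}}+\int_0^T\norm{E(t)}_{B_{\sigma+1}}\,dt.
\]
\end{proposition}
\begin{proof}
In~\eqref{N}, call $\{\jb{X'}\le2\jb Y\}$ region I and its complement region II.

\emph{Step 1: the density.} By Lemma~\ref{weight},
\[
B_\sigma(t,k,kt)\lesssim B_\sigma(s,k,ks)\jb{k(t-s)}^\sigma e^{3\jb{k(t-s)}^{1/3}}\qquad(s\le t).
\]
Lemma~\ref{resolvent}(ii) thus bounds $\sD_\sigma[u]$ by the same norm of the source $S_k$ in~\eqref{volterra}. The datum and $E$ contribute $O(d)$, by~\eqref{embed} and the monotonicity of $A$ in time.

Consider a term $\int_0^t\widehat{N[f,g]}(s,k,kt)\,ds$, for which $X=(k,kt)$ and $Y=(\ell,\ell s)$. Write $f_\ell:=\sup_sB_\sigma(s,Y)|\widehat f(s,Y)|$. In region II,~\eqref{Sbounds} gives
\[
B_\sigma(t,X)|\Sh|\lesssim A(s,Y)\jb Y\,(mB_\sigma)(s,X').
\]
By~\eqref{embed} and Minkowski's inequality, this region contributes at most
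\[
C\sD_\sigma[f]\int_0^T\jb s^{1-\sigma}\norm{g(s)}_{mB_\sigma}\,ds\lesssim\sD_\sigma[f]\,\sE_\sigma[g].
\]
In region I, $B_\sigma(s,X)\lesssim B_\sigma(s,Y)A(s,X')$, while $A(s,X')|\widehat g(s,X')|\lesssim\sE_\sigma[g]\jb{X'}^{3-\sigma}$. By Lemma~\ref{weight}(iii), the weighted contribution at $(t,k)$ is at most
\[
Ca^{-3}\sE_\sigma[g]\sum_{\ell\ne0}f_\ell\int_0^t|\ell|\jb{X'}^{8-\sigma}ds\lesssim a^{-3}\sE_\sigma[g]\sum_{\ell\ne0}f_\ell\jb{k-\ell}^{-4},
\]
since $\sigma\ge13$. Apply Young's inequality, with $(f,g)=(g_1,u)$ and $(f,g)=(u,g_2)$, to obtain
\begin{equation}\label{Dbound}
\sD_\sigma[u]\lesssim d+a^{-3}\ep_1\sE_\sigma[u].
\end{equation}

\emph{Step 2: energy estimates.} Let $(B,p)$ be either $(B_{\sigma-3},-2)$ or $(mB_\sigma,2)$. For $|\beta|\le2$,
\begin{equation}\label{reaction}
|\widehat K(\ell)|\,|D_\eta^\beta\Sh|\,B(Y)\lesssim\jb t^p\jb{X'}B_\sigma(Y).
\end{equation}
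This follows from~\eqref{Sbounds} and $|Y|=|\ell|\jb t$. For $B=mB_\sigma$, use $m\le\jb Y$ when $|\beta|\le1$, and $\hbar m\le1$ when $|\beta|=2$.

Apply $D^\alpha_\eta$ to the equation, expand by the Leibniz rule, and pair with $B^2D_\eta^\alpha\widehat u$. By Lemma~\ref{weight}(i), the time derivative of the weight contributes the favourable term
\begin{equation}\label{CK}
-\tfrac12(1+t)^{-3/2}\norm u^2_{\Gamma^{1/2}B}.
\end{equation}
In the term of $N[g_1,u]$ in which no derivative falls on $\Sh$, skew-adjointness allows the outer weight $B(X)$ to be replaced by $B(X)-B(X')$. The remaining contributions are of four kinds.

\begin{enumerate}[label=(\alph*)]
\item For $N[u,\mu]$, the bound $B(X)\lesssim B(Y)B(X')$ and~\eqref{reaction} give the norm $O(\jb t^p\sD_\sigma[u])$.
\item In region I, $B(X)+B(X')\lesssim B(Y)A(X')$. By~\eqref{reaction} and Young's inequality in $k$, this part of $N[f,g]$ has norm $O(\jb t^p\sD_\sigma[f]\norm g_{B_3})$, with or without the replacement. For both nonlinear terms, this is $O(\jb t^p\ep_1\sE_\sigma[u])$.
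\item In region II, $B(X)\lesssim A(Y)B(X')$. Since $\widehat K(\ell)D_\eta^\beta\Sh$ is bounded for $\beta\ne0$, the corresponding terms of $N[g_1,u]$ have norm $O(\ep_1\jb t^{-\sigma}\norm u_B)$. All terms of $N[u,g_2]$ have norm $O(\jb t^{1-\sigma}\sD_\sigma[u]\norm{g_2}_{B_{\sigma+2}})$. Both bounds are $O(\jb t^p\ep_1\sE_\sigma[u])$.
\item There remains the commutator in region II, where $\jb X\simeq\jb{X'}$. By Lemma~\ref{weight}(ii), $|\p_r\log B|\lesssim(1+\Gamma)/r$. Together with~\eqref{Sbounds}, this gives
\[
|B(X)-B(X')|\,|\Sh|\lesssim A(Y)|Y|^2B(X')\,(1+\Gamma(\jb X))^{1/2}(1+\Gamma(\jb{X'}))^{1/2}.
\]
Its contribution to the pairing is thus at most $C\ep_1\jb t^{2-\sigma}\big(\norm u_B^2+\norm u_{\Gamma^{1/2}B}^2\big)$. The second part is absorbed by~\eqref{CK} if $c_1$ is small.
\end{enumerate}
Altogether,
\[
\frac d{dt}\norm u_B^2\lesssim\Big(\jb t^p\big(\sD_\sigma[u]+\ep_1\sE_\sigma[u]\big)+\norm E_{B_{\sigma+1}}\Big)\norm u_B.
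\]
Integrating for both choices of $(B,p)$ gives $\sE_\sigma[u]\lesssim d+\sD_\sigma[u]+\ep_1\sE_\sigma[u]$. Insert~\eqref{Dbound} and take $c_1$ small.
\end{proof}

\section{Uniform damping and the semiclassical limit}\label{secC}
\begin{proof}[Proof of Theorem~\ref{thmC}]
\emph{Step 1: global existence and decay.} Since $\Lambda(0,r)=3\Gamma(r)$, one has $\norm{\hin}_{B_{\sigma+1}}=\ep$. Apply Proposition~\ref{stability} to the solution given by Lemma~\ref{lwp}, with $u=g_1=g$ and $g_2=E=0$. As long as $\sE_\sigma[g]\le c_1a^3$, it gives
\begin{equation}\label{global}
\sE_\sigma[g]\le C\ep.
\end{equation}
If $c_0$ is small, then~\eqref{global} holds throughout the lifespan, by continuity in $T$. The $H^\sigma_2$ norm is then locally bounded, so the solution is global. The density estimate in~\eqref{decay} follows from $\Lambda\ge\Gamma$. Moreover, $|\widehat K(\ell)D^\beta_\eta\Sh|\lesssim\jb t\jb{X'}$ for $|\beta|\le2$, and hence
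\[
\norm{\p_tg}_{H^{\sigma-4}_2}\lesssim\jb t\sum_{\ell\ne0}\jb Y^{\sigma-4}|\rho_\ell(t)|\,\norm{\mu+g}_{H^{\sigma-3}_2}\lesssim\ep\jb t^{-3}.
\]
Integration in time completes the proof of (i).

\emph{Step 2: comparison of two values of $\hbar$.} Under the hypothesis of (ii), Step 1 applies at regularity $\sigma+7$ for every $\hbar\in(0,\delta]$. Let $0<\hbar'<\hbar$. From now on, use the weights with parameters $(a/3,\hbar)$. They are dominated by those with parameters $(a,\hbar)$ and $(a,\hbar')$, by Lemma~\ref{weight}(i) and $m_\hbar\le m_{\hbar'}$. Thus $\sE_{\sigma+7}[g^\hbar]+\sE_{\sigma+7}[g^{\hbar'}]\lesssim\ep$.

The difference $u=g^\hbar-g^{\hbar'}$ vanishes initially and solves the equation of Proposition~\ref{stability} with
\[
g_1=g^\hbar,\qquad g_2=g^{\hbar'},\qquad E=(N^\hbar-N^{\hbar'})[g^{\hbar'},\mu+g^{\hbar'}].
\]
The $j$-th derivative of $z-\Sh(z)$ is $O(\hbar^2|z|^{3-j})$ for $j\le2$. Therefore $|D_\eta^\beta(\Sh-\mathsf S_{\hbar'})|\lesssim\hbar^2|Y|^3\jb{X'}^3$ for $|\beta|\le2$, and
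\[
\norm{E(t)}_{B_{\sigma+1}}\lesssim\hbar^2\sum_{\ell\ne0}|\ell|^{-2}B_{\sigma+4}(t,Y)|\rho^{\hbar'}_\ell(t)|\,\norm{\mu+g^{\hbar'}}_{B_{\sigma+4}}\lesssim\hbar^2\ep\jb t^{-3}.
\]
After decreasing $c_0$, Proposition~\ref{stability} yields
\begin{equation}\label{cauchy}
\sE_\sigma[g^\hbar-g^{\hbar'}]\lesssim\ep\hbar^2\qquad\text{on }[0,\infty).
\end{equation}

\emph{Step 3: the limit.} By~\eqref{cauchy}, $g^{\hbar'}$ converges in $H^{\sigma-3}_2$, uniformly in time, to some $g^0$. By~\eqref{Sbounds} and~\eqref{global}, dominated convergence applies in the time-integrated form of~\eqref{eq}. Hence $g^0$ is the classical solution of the Vlasov equation with datum $\hin$. The bounds of Step 1 pass to the limit and give~\eqref{decay} for $\hbar=0$. Letting $\hbar'\to0$ in~\eqref{cauchy} proves~\eqref{rate} for finite $t$. Both solutions converge in $H^{\sigma-3}_2$ as $t\to\infty$, by Step 1 at regularity $\sigma+7$, so the estimate extends to $t=\infty$.
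\end{proof}

\section{Echo cascades and the sharp threshold}\label{secD}
\begin{proof}[Proof of Theorem~\ref{thmD}]
Constants are independent of $\hbar$ and $n$. Define
\[
w(k):=\prod_{j=1}^{\min\{|k|,n\}}(n/j)^3\qquad(k\in\Z),
\]
so that $w(0)=1$ and $w(1)=n^3$. The ratios $w(k+1)/w(k)$, $k\ge0$, are non-increasing and at least $1$. Hence $w(k+\ell)\le w(k)w(\ell)$. By Stirling's formula, $w(n)\gtrsim n^{-3/2}e^{3n}$.

\emph{Step 1: the data.} Choose $\psi\in C_c^\infty((0,1))$ with $\psi\ge0$ and $\int\psi=1$, and a real even $\chi\in C_c^\infty(\R^2)$ with $\chi(0)=1$. With $\eta=(\eta_1,\eta')$, set
\[
\widehat b(\mp e_1,\eta):=\tfrac12\psi(\pm\eta_1)\chi(\eta'),\qquad\widehat{\uin}(\pm ne_1,\eta):=\frac{\hbar^7}{w(n)}\,\psi(\pm\eta_1-\pi/\hbar)\chi(\eta'),
\]
all other modes being zero. Both functions are real, and $\uin$ has the stated properties for small $\hbar$. Since $\widehat b(k,kt)=0$ for $t\ge0$, the function $g=\hbar n^3b$ is an exact solution of~\eqref{eq}.

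Write $g=\hbar n^3b+u$. Only modes in $\Z e_1$ occur, and~\eqref{eq} is closed on the line $\eta'=0$, which determines the density. So from now on $k$, $\ell$ and $\eta$ are scalars. As $\rho_{-k}=\overline{\rho_k}$, it suffices to consider $k\ge1$.

The background couples $\rho_k(t)$ to $\rho_{k\pm1}(s)$. The coupling to $\rho_{k-1}$ contains the factor $\psi((k-1)s-kt)$, which vanishes for $s\le t$. Hence~\eqref{volterra} becomes
\begin{equation}\label{chain}
\rho_k+\mathcal K_k*\rho_k=\mp\frac{n^3}{\ell^2}\int_0^t\sin\big(\tfrac\hbar2\ell k(t-s)\big)\psi(kt-\ell s)\rho_\ell(s)\,ds+J_k(t),\qquad\ell=k+1,
\end{equation}
with $J_k(t)=\widehat{\uin}(k,kt)+Q_k(t)$ and $Q_k(t):=\int_0^t\widehat{N[u,u]}(s,k,kt)\,ds$.

\emph{Step 2: a linear upper bound.} All norms in this step are in $L^1(0,T)$. Lemma~\ref{resolvent}(ii) gives $\norm{\mathcal R_k}_{L^1}\le Ck^{-2}$. For any source $J$, equation~\eqref{chain} thus implies
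\[
\norm{\rho_k}\le(1+Ck^{-2})\Big(\norm{J_k}+\frac{k+1}k\Big(\frac n{k+1}\Big)^3\norm{\rho_{k+1}}\Big).
\]
Assume that $\norm{\rho_k}$ is bounded in $k$, and iterate. Since $\prod_k(1+Ck^{-2})<\infty$,
\[
w(k)\norm{\rho_k}\lesssim\sum_{\ell\ge k}\frac\ell k\,w(k)\prod_{j=k+1}^\ell\Big(\frac nj\Big)^3\norm{J_\ell}\le\sum_{\ell\ge k}\frac\ell k\,8^{-(\ell-\max\{k,2n\})_+}\,w(\ell)\norm{J_\ell}.
\]
For each $\ell$, the coefficients $(\ell/k)8^{-(\ell-\max\{k,2n\})_+}$ have sum $O(n^2)$ over $k\le\ell$. Therefore
\begin{equation}\label{upper}
\sum_{k\ge1}w(k)\norm{\rho_k}\lesssim n^2\sum_{k\ge1}w(k)\norm{J_k}.
\end{equation}

\emph{Step 3: a linear lower bound.} Let $\rho^{\rm lin}$ be the solution of~\eqref{chain} with $Q=0$ that vanishes for $k>n$. Put $r_k(\zeta):=\rho^{\rm lin}_k(\zeta/k)$. Then $r_k=\phi_k+\mathsf R_k*\phi_k$, where $\mathsf R_k(\zeta)=k^{-1}\mathcal R_k(\zeta/k)$, $\phi_n=\widehat{\uin}(n,\cdot)$ and, for $\ell=k+1\le n$,
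\[
\phi_k(\zeta)=\mp\Big(\frac n\ell\Big)^3\int\sin\Big(\tfrac\hbar2\big(\zeta'+\ell(\zeta-\zeta')\big)\Big)\psi(\zeta-\zeta')\,r_\ell(\zeta')\,d\zeta'.
\]
All these functions are supported in $\zeta\ge\pi/\hbar$. Moreover,
\[
|\mathsf R_k(\zeta)|\le Ck^{-2}e^{-\theta\zeta},\qquad\Big|1+\int\mathsf R_k\Big|=|\mathcal D(0,k)|^{-1}\ge(1+Ck^{-2})^{-1}.
\]
Normalise by $n_k:=\hbar^7/w(k)$, so that $n_k=(n/\ell)^3n_\ell$, and define
\[
\alpha_k:=n_k^{-1}\int|r_k|,\qquad\beta_k:=n_k^{-1}\int|\zeta-\pi/\hbar|\,|r_k|,\qquad\iota_k:=n_k^{-1}\Big|\int r_k\Big|.
\]
Initially $\alpha_n+\beta_n\lesssim1$ and $\iota_n\gtrsim1$. Young's inequality gives $\alpha_k\le(1+Ck^{-2})\alpha_\ell$ and $\beta_k\le(1+Ck^{-2})(\beta_\ell+C\alpha_\ell)$. Hence $\alpha_k\lesssim1$ and $\beta_k\lesssim n$ for all $k\le n$. On the support of the integrand, the sine differs from $\sin(\pi/2)=1$ by at most $\hbar(|\zeta'-\pi/\hbar|+\ell)$. Consequently
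\[
\iota_k\ge(1+Ck^{-2})^{-1}\big(\iota_\ell-\hbar(\beta_\ell+\ell\alpha_\ell)\big),\qquad\text{so that}\qquad\iota_1\ge c-C\hbar n^2.
\]
The part of $n_1^{-1}\int|r_1|$ coming from $\zeta>4/\hbar$ is $O(\hbar\beta_1)$. Since $\hbar n^2\le\hbar^{1/3}$, it follows for small $\hbar$ that
\begin{equation}\label{lower}
n^3\int_{\pi/\hbar}^{4/\hbar}|\rho_1^{\rm lin}(t)|\,dt\gtrsim\hbar^7.
\end{equation}

\emph{Step 4: the nonlinear error.} For $T\le4/\hbar$ within the lifespan, set
\[
P:=\sum_{k\ne0}w(k)\norm{\rho_k}_{L^1(0,T)},\qquad U:=\sup_{t\le T}\sum_kw(k)\sup_\eta|\widehat u(t,k,\eta)|.
\]
These are finite and continuous in $T$, because $w$ is bounded and the $\ell^1_kL^\infty_\eta$ norm is propagated by Gr\"onwall's inequality, as in~\eqref{gronwall}. Using $|\Sh|\le2/\hbar$, $\hbar n^3\le1$ and the submultiplicativity of $w$ in~\eqref{N} gives
\[
U\lesssim\hbar^7+\hbar^{-1}P\,(n^3+U),\qquad\sum_kw(k)\norm{Q_k}_{L^1(0,T)}\lesssim\hbar^{-2}PU.
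\]
By~\eqref{upper}, $P\lesssim n^2(\hbar^7+\hbar^{-2}PU)$. As $n^3\le1/\hbar$, a continuity argument shows that
\[
P\lesssim n^2\hbar^7,\qquad U\lesssim n^5\hbar^6
\]
for small $\hbar$. By~\eqref{gronwall}, the solution then exists on $[0,4/\hbar]$. The difference $\rho-\rho^{\rm lin}$ solves~\eqref{chain} with source $Q$, so~\eqref{upper} yields
\[
n^3\norm{\rho_1-\rho_1^{\rm lin}}_{L^1(0,4/\hbar)}\lesssim n^2\hbar^{-2}PU\lesssim n^9\hbar^{11}\le\hbar^8.
\]
Thus~\eqref{lower} holds for $\rho_1$ as well. The interval has length less than $1/\hbar$, so the supremum of $|\rho_1|$ over it is at least $c\hbar^8n^{-3}\ge c\hbar^9$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), take $a:=\frac13\hbar^{1/3}\ln\hbar^{-1}\le1$. If $r\ge1/\hbar$, then $3a\,m_\hbar(r)^{1/3}=\ln\hbar^{-1}\le\ln r$. If $r\le1/\hbar$, then, with $x=\hbar r\le1$,
\[
3a\,m_\hbar(r)^{1/3}=x^{1/3}\big(\ln r+\ln x^{-1}\big)\le\ln r+3/e.
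\]
Hence $\norm{\hin}_{\G_\hbar^{\sigma-1,3a}}\le4\norm{\hin}_{H^\sigma_2}$. Theorem~\ref{thmC}(i) applies, with $\sigma-2$ in place of $\sigma$, as soon as $4\norm{\hin}_{H^\sigma_2}\le\frac{c_0}{27}\hbar(\ln\hbar^{-1})^3$.

For (ii), take $n=\lceil\sigma\ln\hbar^{-1}\rceil$ in Theorem~\ref{thmD}. Then $\norm{\uin}_{H^\sigma_2}\le(4/\hbar)^\sigma\hbar^6e^{-3n}\le\hbar$ for small $\hbar$, while $\norm{\hbar n^3b}_{H^\sigma_2}\lesssim_\sigma\hbar(\ln\hbar^{-1})^3$. Finally, $\hbar^9\ge t^{-9}$ for $t\ge\pi/\hbar$.
\end{proof}

\end{document}
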